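\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\form}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}
\title{The level of real affine algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

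\begin{abstract}
Let $A$ be a finitely generated $\R$-algebra of dimension $d$, with no
real points. We show that $-1$ is a sum of $4d+2$ squares in $A$.
The previous bound was exponential in $d$, and $d+1$ squares are
sometimes necessary. The proof rests on a version of Serre's splitting
theorem for quadratic spaces over any noetherian ring containing $1/2$,
whose hypothesis involves only the residue fields.
\end{abstract}
\maketitle

If $A$ is a finitely generated $\R$-algebra with no real points, then
$-1$ is a sum of squares in $A$; the least number of squares needed is
the \emph{level} $s(A)$. Complex conjugation acts freely on the space of
complex points of $A$, and the topology of this action bounds the level
from below. In this way Dai, Lam and Peng \cite{DLP} showed that the
$d$-dimensional algebra
\[ \R[x_0,\dots,x_d]/(1+x_0^2+\dots+x_d^2) \]
has level $d+1$. This raises the problem of how large the level can be
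in dimension $d$; see \cite{CDLR} and \cite{DL} for the background.
Mah\'e \cite{Mahe} proved that it is bounded, by $2^{d+1}+d-1$. As far
as we know, it has remained open whether the true rate of growth is
linear, exponential, or something in between.

In this paper we prove that the growth is linear. For every such algebra
$A$ of dimension $d$, smooth or not, we have
\[ s(A)\le 4d+2 \]
(see Theorem \ref{main}). As a consequence, sums of $4d+2$ squares
suffice in the real Nullstellensatz and in the Positivstellensatz
(Theorem \ref{PSS}). We do not determine the best constant.

There are two ingredients. The first has nothing to do with $\R$. Let
$E$ be a quadratic space over a noetherian ring $A$ containing $1/2$,
and suppose that the Witt index of $E$ over each residue field $k(\fp)$
exceeds $\dim A/\fp$. We show in Theorem \ref{split} that $E$ splits off
a hyperbolic plane. This is the quadratic analogue of the theorems of
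Serre \cite{Serre} and Eisenbud--Evans \cite{EE}. It implies that
\[ s(A)\le\max\{\sigma+d+1,\ 3d+1\} \]
if $\dim A=d$ and all residue fields of $A$ have level at most $\sigma$.
The closest results known to us concern regular rings. Panin
\cite{Panin} proved that a generically isotropic space over a regular
local ring containing $\mathbb{Q}$ is isotropic. Asok, Hoyois and Wendt
\cite{AHW} used $\mathbb{A}^1$-homotopy theory to obtain splitting
theorems for generically split spaces over smooth affine varieties.

The second ingredient is a linear bound for $\sigma$. Pfister
\cite{Pfister} showed that a nonreal function field of dimension $d$
over $\R$ has level at most $2^d$. Benoist \cite{Benoist} gained a
factor of $2$ in some cases; see also the survey \cite{BenoistEMS}. We
prove the bound $3d+1$ in Theorem \ref{fields}, by projecting to a real
torus and approximating equivariant functions on the complex points
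lying over it. By itself, this would only give a quadratic bound for
$s(A)$ (see Remark \ref{naive}).

Here is the plan of the paper. Section \ref{sec:levels} collects some
facts about levels, and Section \ref{sec:split} contains the splitting
theorem. In Section \ref{sec:norms} we construct norms which are
negative everywhere on a torus. We use them in Section \ref{sec:torus}
to write positive functions on the torus as sums of few squares. The
main theorem is proven in Section \ref{sec:main}, and applied to
algebras with real points in Section \ref{sec:PSS}. The Appendix proves
the transitivity theorem of Roy and Bass in the form we need.

\begin{notation}
All rings are commutative and contain $1/2$; the zero ring has dimension
$-1$. A \emph{quadratic space} over $A$ is a finitely generated
projective module $E$ with a nonsingular symmetric bilinear form
$\form{\ ,\ }$. A vector $v$ is \emph{isotropic} if $\form{v,v}=0$, and
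\emph{unimodular} if $\form{v,u}=1$ for some $u$. We write $H$ for the
hyperbolic plane, $m\form1$ for the sum of $m$ squares, and $\ind$ for
the Witt index over a field. A \emph{real point} of an $\R$-algebra is
an $\R$-algebra map to $\R$.
\end{notation}

\section{Levels and Witt indices}\label{sec:levels}

We refer to \cite{Lam} for quadratic forms over fields. Recall that an
isotropic Pfister form is hyperbolic, that the nonzero values of a
Pfister form are a group, and that the level of a nonreal field is a
power of~$2$.

\begin{lemma}\label{index}
If $k$ is a field of level $s$, then $\ind(m\form1)\ge\min\{m-s,\,m/3\}$.
\end{lemma}

\begin{proof}
The Pfister form $2s\form1$ is hyperbolic. Write $m=2sn+r$ with
$0\le r<2s$. As $r\form1$ has codimension $2s-r$ in $2s\form1$, its
index is at least $r-s$. Hence $\ind(m\form1)\ge sn+\max\{0,r-s\}$.
This is at least $m-s$ if $n=0$, and at least $m/3$ if $n\ge1$.
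\end{proof}

\begin{lemma}\label{plane}
Let $E$ be a quadratic space over $A$.

\noindent
(i) If $E$ has a unimodular isotropic vector, then $E\cong H\perp E'$,
and every element of $A$ has the form $\form{w,w}$.

\noindent
(ii) If $A$ is complete with respect to an ideal $I$, every unimodular
isotropic vector of $E/IE$ lifts to one of $E$.
\end{lemma}

\begin{proof}
(i) Suppose that $\form{v,v}=0$ and $\form{v,u}=1$, and set
$u'=u-\frac12\form{u,u}v$. Then $v$ and $u'$ span a hyperbolic plane,
and $w=v+\frac12au'$ has $\form{w,w}=a$.

(ii) Let $v$ be any lift. Since $I$ is in the Jacobson radical, there is
a $u$ with $\form{v,u}=1$. By Hensel's lemma, the equation
$\form{v,v}+2t+\form{u,u}t^2=0$ has a solution $t\in I$, and $v+tu$ is
the required vector.
\end{proof}

The level of a ring is not bounded by the levels of its residue fields
alone. Here is a variant of the example in \cite{DLP} which shows this.

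\begin{example}\label{octahedron}
Let $A$ be the quotient of $\R[a_0,b_0,\dots,a_d,b_d]$ by the relations
$a_j^2+b_j^2=0$ and $\sum a_j=1$. It has dimension $d$. Every residue
field has level $1$, because some $a_j$ is nonzero there.

The complex points $a_j=|\xi_j|$, $b_j=i\xi_j$, with $\xi_j\in\R$ and
$\sum|\xi_j|=1$, form a sphere $S^d$ on which conjugation is the
antipodal map. If $-1=y_1^2+\dots+y_m^2$ in $A$, the imaginary parts of
the $y_j$ define an odd map from $S^d$ to $\R^m-\{0\}$. By the
Borsuk--Ulam theorem, $s(A)\ge d+1$.
\end{example}

\begin{remark}\label{naive}
Let $A$ be reduced and noetherian of dimension $d$, with residue fields
of level at most $\sigma$. Then $(\sigma+1)\form1$ contains $H$ over the
total ring of fractions. Clearing denominators, we find a nonzerodivisor
$t$ such that every element of $tA$ is a sum of $\sigma+1$ squares.
Thus $s(A)\le s(A/tA)+\sigma+1$, and induction yields
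$s(A)\le(\sigma+1)(d+1)$. The point of the next section is to use the
same squares at every stage of the induction.
\end{remark}

\section{Splitting off a hyperbolic plane}\label{sec:split}

Let $E=H^r\perp E_0$ be a quadratic space over a ring $B$, and let
$e_j,f_j$ be a basis of the $j$th copy of $H$, consisting of isotropic
vectors with $\form{e_j,f_j}=1$.

\begin{definition}\label{Eichler}
Let $u$ be $e_j$ or $f_j$, and let $w$ be orthogonal to both $e_j$ and
$f_j$. The \emph{Eichler transformation} $T_{u,w}$ is the isometry of
$E$ given by
\[
T_{u,w}(v)=v+\form{v,u}\,w
 -\bigl(\form{v,w}+\tfrac12\form{w,w}\form{v,u}\bigr)\,u .
\]
\end{definition}

The following result goes back to Roy \cite{Roy} and Bass
\cite{BassUnitary}. A proof is given in the Appendix.

\begin{proposition}[Roy, Bass]\label{transitive}
If $B$ is noetherian and $r\ge\dim B+2$, every unimodular isotropic
vector of $H^r\perp E_0$ is the image of $e_1$ under a product of
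Eichler transformations.
\end{proposition}

Here the hyperbolic planes are given in advance. To produce one, we
shall approximate a formal solution along a divisor by a solution on its
complement. This is in the spirit of Kneser's strong approximation
theorem \cite{Kneser} and of Plumstead's patching \cite{Plumstead}.

\begin{theorem}\label{split}
Let $E$ be a quadratic space over a noetherian ring $A$ of finite
dimension. Suppose that
\[ \ind\bigl(E\otimes k(\fp)\bigr)>\dim A/\fp \]
for every prime ideal $\fp$. Then $E\cong H\perp E'$.
\end{theorem}

\begin{proof}
By Lemma \ref{plane}(i), it suffices to find a unimodular isotropic
vector. The hypothesis passes to quotients of $A$, and we use induction
on $\dim A$, the case $A=0$ being trivial. By Lemma \ref{plane}(ii), we
may assume that $A$ is reduced.

Let $\fp_1,\dots,\fp_n$ be the minimal primes, and set $D_j=A/\fp_j$ and
$r_j=1+\dim D_j$. The total ring of fractions of $A$ is
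$\prod k(\fp_j)$, and $E\otimes k(\fp_j)$ contains $H^{r_j}$. Hence
there is a nonzerodivisor $t$ of $A$ such that
\[
A[1/t]=\prod D_j[1/t] \quad\text{and}\quad
E\otimes D_j[1/t]=H^{r_j}\perp E_j .
\]
We use a hat for $t$-adic completion. Since $\dim A/tA<\dim A$, the
space $E/tE$ has a unimodular isotropic vector. By Lemma
\ref{plane}(ii), so does $\hat E$; call it $\hat v$.

Now $\hat A[1/t]$ is the product of the noetherian rings
$B_j=\hat D_j[1/t]$. We have $\dim\hat D_j\le\dim D_j$, and $t$ belongs
to every maximal ideal of $\hat D_j$. Therefore
\[ \dim B_j\le\dim D_j-1=r_j-2. \]
By Proposition \ref{transitive}, the image of $\hat v$ in $E\otimes B_j$
has the form
\begin{equation}\label{word}
T_{u_1,w_1}\cdots T_{u_N,w_N}(e_1).
\end{equation}
(If $B_j=0$ we take the empty product.) The vectors $e_1$ and $u_l$ are
defined over $D_j[1/t]$. So is the direct summand in which each $w_l$ is
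required to lie.

As $t$ is a nonzerodivisor of $\hat A$, we may regard $\hat E$ as a
submodule of $\hat E[1/t]$. Give $\hat E[1/t]$ the topology in which the
$t^m\hat E$ are a basis of neighborhoods of $0$. Then $E[1/t]$ is dense,
and \eqref{word} is a continuous function of $w_1,\dots,w_N$. For each
$j$, replace the $w_l$ by nearby vectors in the same summands, defined
over $D_j[1/t]$. Since Eichler transformations are isometries, this
produces a unimodular isotropic vector $v$ of $E[1/t]$, and we can
arrange that
\[ v-\hat v\in t\hat E . \]

The map $E[1/t]/E\to\hat E[1/t]/\hat E$ is injective, because
$E/t^mE=\hat E/t^m\hat E$ for all $m$. Hence $v$ belongs to $E$. It is
isotropic, because $A$ is a subring of $A[1/t]$. It is unimodular over
$A[1/t]$, and it agrees with $\hat v$ modulo $t$, so it is unimodular
over $A$.
\end{proof}

\begin{example}\label{sharp}
Let $E=P\oplus P^*$ be the hyperbolic space on a projective module $P$.
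If $E$ contains $H$, it contains a vector $(p,\lambda)$ with
$\lambda(p)=1$, so $P$ has a free summand. Thus Theorem \ref{split}
contains Serre's theorem that $P$ has a free summand when its rank
exceeds $\dim A$.

This also shows that the inequality in Theorem \ref{split} must be
strict. Let $A$ and $L$ be the even and odd polynomial functions on
$S^d$, and take $P=L^{\oplus d}$. Then $E$ has index $d$ at every prime,
but $P$ has no free summand, by the Borsuk--Ulam theorem.
\end{example}

\begin{example}
Let $A$ be a finitely generated $\C$-algebra of dimension $d$. By the
Tsen--Lang theorem, an anisotropic form over a residue field of $A$ has
rank at most $2^d$. Hence every quadratic space of rank $>2^d+2d$ splits
off $H$, and every element of the Witt group $W(A)$ is represented by a
space of rank at most $2^d+2d$.
\end{example}

\begin{corollary}\label{local-global}
Let $A$ be a noetherian ring of dimension $d$, all of whose residue
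fields have level at most $\sigma$. Set $m=\max\{\sigma+d+1,\ 3d+1\}$.
Then $m\form1$ splits off $H$ over $A$. In particular, every element of
$A$ is a sum of $m$ squares, and $s(A)\le m$.
\end{corollary}

\begin{proof}
By Lemma \ref{index}, $m\form1$ has index $>d$ over every residue field.
Now apply Theorem \ref{split} and Lemma \ref{plane}(i).
\end{proof}

\section{Negative norms}\label{sec:norms}

Let $T=T^d$ be the torus $\bP^1(\R)^d$. We write $R=R_d$ for the subring
of $\R(x_1,\dots,x_d)$ consisting of the quotients $F/G$, where $F$ and
$G$ are real forms on $(\bP^1)^d$ of the same multidegree and $G$ has no
zero on $T$. We say that an element of $R$ is \emph{positive} if it is
$>0$ at every point of $T$.

The ring $R$ is obtained from the coordinate ring of a product of $d$
circles by inverting the functions with no real zero. Hence it is a
normal noetherian domain, and it is dense in the continuous functions on
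$T$. Its maximal ideals are the points of $T$, since an ideal with no
zero on $T$ contains a positive sum of squares, which is a unit.

\begin{definition}
If $B$ is a finite $R$-algebra, $X_B$ denotes the space of $\R$-algebra
maps $B\to\C$, with the involution $p\mapsto\bar p$. We regard elements
of $B$ as functions on $X_B$. A function $\varphi:X_B\to\C$ is
\emph{equivariant} if $\varphi(\bar p)=\overline{\varphi(p)}$.
\end{definition}

A choice of $N$ generators of $B$ identifies $X_B$ with a compact
semialgebraic subset of $T\times\C^N$. The projection $X_B\to T$ has
finite fibers, so $\dim X_B\le d$. The fixed points of the involution
are the real points of $B$.

\begin{lemma}\label{approx}
Every continuous equivariant function $\varphi$ on $X_B$ is a uniform
limit of elements of $B$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. For each $\tau\in T$, the Chinese Remainder Theorem
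provides an element $b_\tau$ of $B$ which agrees with $\varphi$ on the
fiber over $\tau$. As $X_B$ is compact, we have
$|b_\tau-\varphi|<\varepsilon$ over a neighborhood of $\tau$. If
$\{\chi_\tau\}$ is a finite partition of unity subordinate to these
neighborhoods, then $|\sum\chi_\tau b_\tau-\varphi|<\varepsilon$ on
$X_B$. It remains to approximate the $\chi_\tau$ by elements of $R$.
\end{proof}

The next result says that a continuous square root of $e$ gives rise to
a norm from $B[\sqrt e]$ which lies in $R$ and is negative everywhere.

\begin{proposition}\label{norm}
Let $B$ be an $R$-algebra, and let $e\in B$ be a root of a monic
polynomial $P\in R[Z]$ of degree $n\ge1$. Suppose that, at every point
of $T$, all complex roots of $P$ have positive real part. Then there are
$\alpha,\beta\in B$ and a positive $u\in R$ such that
\[ \alpha^2-e\beta^2=-u . \]
\end{proposition}

\begin{proof}
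Write formally $P=\prod_{j=1}^n(Z-z_j^2)$, and set
\[ N_P(Y)=\prod\,(Y\pm z_1\pm\dots\pm z_n), \]
the product being taken over all $2^n$ choices of sign. This is even in
each $z_j$ and symmetric, so its coefficients are universal polynomials
in those of $P$. Thus $N_P$ is defined for a monic polynomial over any
ring.

Over $B$ we have $P=(Z-e)Q$ with $Q$ monic. For $c\in R$, we therefore
have the following identity in $B[\sqrt e]=B[z]/(z^2-e)$:
\[ N_P(c)=N_Q(c+\sqrt e)\,N_Q(c-\sqrt e). \]
Writing $N_Q(c+\sqrt e)=\alpha+\beta\sqrt e$, we get
$N_P(c)=\alpha^2-e\beta^2$. It remains to choose $c$ so that the element
$N_P(c)$ of $R$ is negative on $T$.

At a point of $T$, take the $z_j$ to be the principal square roots of
the roots of $P$. By compactness there is a $\delta>0$, independent of
the point, such that $\Re z_j\ge\delta$. Conjugation permutes the $z_j$,
so $h=\sum z_j$ is a continuous real function on $T$. Choose $c\in R$
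with
\[ h-2\delta<c<h . \]
The factor $c-h$ of $N_P(c)$ is negative. Every other factor has real
part at least $c-h+2\delta>0$. These other factors are permuted by
conjugation, so their product is positive. Hence $N_P(c)<0$.
\end{proof}

\begin{remark}\label{applies}
Suppose that $B$ is finite over $R$ and that $\Re e>0$ on $X_B$. Then
Proposition \ref{norm} applies in each of the following two cases.

(i) $B$ is a nonzero free $R$-module. Take $P$ to be the characteristic
polynomial of $e$. Its roots at $\tau$ are the values of $e$ on the
fiber over $\tau$.

(ii) $B$ is a domain containing $R$. Take $P$ to be the minimal
polynomial of $e$. As $R$ is normal, $P$ lies in $R[Z]$ and
$R[e]=R[Z]/(P)$. By lying-over, every root of $P$ at $\tau$ is a value
of $e$ on $X_B$.
\end{remark}

\section{Positive functions on the torus}\label{sec:torus}

We shall need the following case of the Quadratic Value Theorem; see
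\cite[Thm.\,18.3]{EKM}.

\begin{lemma}\label{value}
Let $\pi$ be a Pfister form over a field $k$, and $P\in k[t]$ a monic
polynomial. If $\pi$ is isotropic over $k[t]/(Q)$ for every irreducible
factor $Q$ of $P$, then $\pi$ represents $P$ over $k(t)$.
\end{lemma}

\begin{proposition}\label{step}
Let $u\in R_d$ be positive, with $d\ge1$. Then there is a positive
$a\in R_{d-1}$ such that $\form{1,1,a,a}$ represents $u$ over
$\R(x_1,\dots,x_d)$.
\end{proposition}

\begin{proof}
Set $t=x_d$ and $k=\R(x_1,\dots,x_{d-1})$. Write $u=F/G$, where the
forms $F$ and $G$ have no zero on $T^d$. Their leading coefficients in
$t$ are their restrictions to $t=\infty$, so they have no zero on
$T^{d-1}$. Dividing by them, we obtain $u=cP_1/P_2$, where
$c\in R_{d-1}$ is positive and $P_1,P_2\in R_{d-1}[t]$ are monic. Up to
a square, $u$ equals $cP$, where $P=P_1P_2$. At each point of $T^{d-1}$,
the polynomial $P$ has no real root.

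Set $B_1=R_{d-1}[t]/(P)$. Since $t$ is nowhere real on $X_{B_1}$, the
function $i\cdot\mathrm{sign}(\Im t)$ is continuous and equivariant. By
Lemma \ref{approx}, there is a $y\in B_1$ so close to it that
$\Re(-y^2)>0$ on $X_{B_1}$. We apply Proposition \ref{norm} to the
element $e=(-y^2,c)$ of $B=B_1\times R_{d-1}$, using Remark
\ref{applies}(i). This gives a positive $a\in R_{d-1}$ and equations
\begin{align*}
\alpha_1^2+(y\beta_1)^2+a&=0 &&\text{in } B_1,\\
\alpha_2^2+a&=c\,\beta_2^2 &&\text{in } R_{d-1}.
\end{align*}
Let $\pi$ be the Pfister form $\form{1,1,a,a}$ over $k$. By the first
equation, $\pi$ is isotropic modulo every irreducible factor of $P$, so
it represents $P$ by Lemma \ref{value}. In the second equation
$\beta_2\ne0$, because $a$ is positive, so $\pi$ represents $c$. Hence
$\pi$ represents $cP$ and $u$.
\end{proof}

\begin{corollary}\label{torus}
If $d\ge1$, every positive element of $R_d$ is a sum of $2d$ squares in
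$\R(x_1,\dots,x_d)$.
\end{corollary}

\begin{proof}
For $d=1$, a positive rational function is a sum of two squares. If
$d\ge2$, Proposition \ref{step} gives $u=f_1^2+f_2^2+a(g_1^2+g_2^2)$,
and by induction $a$ is a sum of $2d-2$ squares. Grouping these in
pairs, and using the two-square identity, we see that $a(g_1^2+g_2^2)$
is also a sum of $2d-2$ squares.
\end{proof}

\section{Algebras without real points}\label{sec:main}

We first treat function fields. For this we need a form of Noether
normalization with target $(\bP^1)^d$.

\begin{lemma}\label{Noether}
Let $V$ be an integral projective variety of dimension $d$ over $\R$.
Then there are an integral projective variety $V'$, a birational
morphism $V'\to V$, and a finite surjection $V'\to(\bP^1)^d$, all
defined over $\R$.
\end{lemma}

\begin{proof}
Embed $V$ in a projective space. Given pencils of real forms
$(F_l,G_l)$, for $1\le l\le j$, let $\Gamma_j\subset V\times(\bP^1)^j$
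be defined by the equations $\lambda_lF_l=\mu_lG_l$, where
$(\lambda_l:\mu_l)$ are coordinates on the $l$th factor. We choose the
pencils inductively, so that every complex fiber $\Gamma_{j,x}$ of
$\Gamma_j\to(\bP^1)^j$ has dimension at most $d-j$.

Suppose this has been done for some $j<d$. Consider the pairs $(x,F)$,
where $F$ is a complex form of degree $j+1$, such that
$\Gamma_{j,x}\cap\{F=0\}$ has dimension $d-j$. They form a closed set.
Vanishing on a variety of positive dimension imposes at least $j+2$
linear conditions on $F$. So, for each $x$, these $F$ form a finite
union of subspaces of codimension at least $j+2$. As $x$ varies, they
sweep out a closed cone of codimension at least $2$. A general real
pencil contains no nonzero element of this cone, and has $G_{j+1}\ne0$
on $V$. This completes the induction.

Let $V'\subseteq\Gamma_d$ be the closure of the graph of
$(F_1/G_1,\dots,F_d/G_d)$. It is finite over $(\bP^1)^d$, and it
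surjects because it has dimension $d$.
\end{proof}

\begin{theorem}\label{fields}
Let $K$ be a nonreal field, finitely generated of transcendence degree
$d$ over $\R$. Then $s(K)\le3d+1$.
\end{theorem}

\begin{proof}
If $d=0$ then $K=\C$, so suppose that $d\ge1$. A smooth projective model
$V$ of $K$ has no real points, because a smooth real point would give an
ordering of $K$. Let $V'$ be as in Lemma \ref{Noether}, and let
$\Spec B$ be its base change along $\Spec R\to(\bP^1)^d$. Then $B$ is a
domain with field of fractions $K$. It is finite over its subring $R$,
and has no real points.

Let $b_1,\dots,b_N$ generate $B$ over $R$, with $N>d$. Their imaginary
parts have no common zero on $X_B$, so they define a semialgebraic map
$X_B\to\bP^{N-1}(\R)$. Its image has dimension at most $d$, and
therefore misses a general linear subspace of codimension $d+1$.
Projecting from this subspace and normalizing, we obtain a continuous
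map
\[
\phi=(\phi_0,\dots,\phi_d):X_B\to S^d, \qquad \phi(\bar p)=-\phi(p).
\]
The functions $i\phi_l$ are equivariant, and their squares add up to
$-1$. By Lemma \ref{approx}, there are $y_0,\dots,y_d\in B$ such that
$e=-\sum y_l^2$ has positive real part on $X_B$. By Proposition
\ref{norm} and Remark \ref{applies}(ii), there is an equation
\[ u+\alpha^2+\sum_{l=0}^d(\beta y_l)^2=0 \]
in $B$, with $u\in R$ positive. By Corollary \ref{torus}, $u$ is a sum
of $2d$ squares in $K$, not all zero. Thus $(3d+2)\form1$ is isotropic
over $K$.
\end{proof}

\begin{theorem}\label{main}
Let $A$ be a finitely generated $\R$-algebra of dimension $d$ with no
real points. Then every element of $A$ is a sum of $4d+2$ squares. In
particular,
\[ s(A)\le4d+2 . \]
\end{theorem}

\begin{proof}
Every residue field of $A$ is finitely generated over $\R$, of
transcendence degree at most $d$. It is nonreal by the Artin--Lang
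theorem \cite[4.1.2]{BCR}, so it has level at most $3d+1$ by Theorem
\ref{fields}. Now apply Corollary \ref{local-global} with $\sigma=3d+1$.
\end{proof}

Combining this with \cite{DLP}, or with Example \ref{octahedron}, we
obtain the rate of growth.

\begin{corollary}
Let $s_d$ be the largest level of a finitely generated $\R$-algebra of
dimension $d$ with no real points. Then $d+1\le s_d\le4d+2$.
\end{corollary}

\begin{remark}
Since the level of a field is a power of $2$, we may take $\sigma$ to be
the largest power of $2$ not exceeding $3d+1$. For $d=3,4,5,6$ this
gives $s_d\le12,13,22,23$, where $2^{d+1}+d-1$ takes the values
$18,35,68,133$. When $d\ge2$ is a power of $2$, it gives $s_d\le3d+1$.
\end{remark}

\begin{remark}
Section \ref{sec:norms} relies on uniform approximation, and we do not
claim Theorem \ref{main} over a nonarchimedean real closed field. Over
such a field, Corollary \ref{local-global} and Pfister's bound
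$\sigma=2^d$ still give $s(A)\le2^d+d+1$.
\end{remark}

\section{Algebras with real points}\label{sec:PSS}

Now let $A$ be any finitely generated $\R$-algebra of dimension $d$.
Given $g_1,\dots,g_r$ in $A$, let $S$ be the set of real points of $A$
at which all $g_j\ge0$. We write $\Sigma$ for the set of elements
\[ \sum_{J\subseteq\{1,\dots,r\}}\sigma_J\prod_{j\in J}g_j \]
in which each $\sigma_J$ is a sum of $4d+2$ squares in $A$. When $r=0$,
these are just the sums of $4d+2$ squares. Without the bound on the
number of squares, the following result is the theorem of Krivine and
Stengle; see \cite[\S4.4]{BCR}.

\begin{theorem}\label{PSS}
Let $f$ be an element of $A$.

\noindent
(i) If $f>0$ on $S$, then $f\sigma=1+\sigma'$ for some
$\sigma,\sigma'\in\Sigma$.

\noindent
(ii) If $f\ge0$ on $S$, then $f\sigma=f^{2N}+\sigma'$ for some $N$ and
$\sigma,\sigma'\in\Sigma$.

\noindent
(iii) If $f=0$ on $S$, then $f^{2N}+\sigma=0$ for some $N$ and
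$\sigma\in\Sigma$.
\end{theorem}

\begin{proof}
Set $A'=A[y_1,\dots,y_r]/(y_j^2-g_j)$ and $A''=A'[y_0]/(y_0^2+f)$. These
algebras have dimension $d$, and are free over $A$ on the squarefree
monomials in the $y_j$.

In case (i), $A''$ has no real points. By Theorem \ref{main}, $-1$ is a
sum of $4d+2$ squares in $A''$. Taking the coefficient of the monomial
$1$ yields $-1=\sigma'-f\sigma$. In case (ii) we apply the same argument
to $A''[1/f]$, and in case (iii) to $A'[1/f]$; we then multiply by a
large even power of $f$.
\end{proof}

\begin{example}
Take $r=0$, and let $f=1$ in the algebra of Example \ref{octahedron}.
Then (iii) requires at least $d+1$ squares. Thus the number of squares
in Theorem \ref{PSS} has the correct order of magnitude.
\end{example}

\appendix
\section{Eichler transformations}

In this appendix we prove Proposition \ref{transitive}. We use Bass's
stable range theorem \cite[V.3.5]{Bass}:

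\smallskip\noindent
(SR) \emph{If $(a_1,\dots,a_n,c)$ is a unimodular row over a noetherian
ring of dimension $<n$, then $(a_1+t_1c,\dots,a_n+t_nc)$ is unimodular
for suitable $t_j$.}
\smallskip

\noindent
We also use prime avoidance in the following form. If the ideal $aB+I$
is contained in none of finitely many primes, then some element of $a+I$
lies in none of them.

Write a vector of $H^r\perp E_0$ as $v=\sum(x_je_j+y_jf_j)+z$, with
$z\in E_0$. For $w\in E_0$, $t\in B$ and $j\ne l$, Definition
\ref{Eichler} gives the following moves; the coordinates not listed are
unchanged.
\[
\begin{array}{llll}
(M_0)& T_{f_j,w}:   & z\mapsto z+x_jw,\quad
     & y_j\mapsto y_j-\form{z,w}-\tfrac12\form{w,w}x_j;\\[2pt]
(M_1)& T_{f_j,te_l}:& x_l\mapsto x_l+tx_j,\quad & y_j\mapsto y_j-ty_l;\\[2pt]
(M_2)& T_{e_j,te_l}:& x_l\mapsto x_l+ty_j,\quad & x_j\mapsto x_j-ty_l;\\[2pt]
(M_3)& T_{f_j,tf_l}:& y_l\mapsto y_l+tx_j,\quad & y_j\mapsto y_j-tx_l.
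\end{array}
\]
We write $x$ for the row $(x_1,\dots,x_r)$ and $x'$ for
$(x_2,\dots,x_r)$, and similarly for $y$.

\begin{lemma}\label{unimodular}
If $B$ is noetherian and $r\ge\dim B+2$, any unimodular vector $v$ can
be moved by Eichler transformations to a vector for which $x'$ is
unimodular.
\end{lemma}

\begin{proof}
We use induction on $\dim B$, the case $B=0$ being trivial.

\smallskip\noindent{\it Step 1.}
Modulo the ideal $(x)$, the row $(y,\form{z,w})$ is unimodular for some
$w\in E_0$. By (SR) and the moves $M_0$, we can make $y$ unimodular
modulo $(x)$. Thus $(x,y)$ is unimodular.

\smallskip\noindent{\it Step 2.}
The moves $M_1$ do not change the ideal $(y)$. Using (SR) and these
moves with $j=1$, we make $x'$ unimodular modulo $(y)$. The moves $M_1$
with $l=1$ do not change $x'$. Using them and (SR), we make $y'$
unimodular modulo $(x')$. Thus the ideals $I=(x')$ and $J=(y')$ satisfy
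$I+J=B$.

\smallskip\noindent{\it Step 3.}
The moves $M_3$ with $j=1$ and $t\in I$ change neither $x'$ nor the
class of $y'$ modulo $I$. They allow us to add any element of $I^2$ to
$y_1$. So we may assume that $y_1$ lies outside every minimal prime not
containing $I$. As we still have $I+J=B$, the ideal $y_1B+J^2$ is now
contained in no minimal prime.

Similarly, the moves $M_1$ with $j=1$ and $t\in J$ preserve the
condition $I+J=B$, and allow us to add any element of $J^2$ to $y_1$.
So we may assume that $y_1$ lies in no minimal prime.

\smallskip\noindent{\it Step 4.}
Now $\dim B/y_1B<\dim B$, and $(x',y')$ is a unimodular vector of
$H^{r-1}$. By induction, Eichler transformations of $H^{r-1}$ over
$B/y_1B$ make $x'$ unimodular modulo $y_1$. They lift to Eichler
transformations over $B$ which fix $y_1$. Thus $(x',y_1)$ is unimodular.
By (SR) and the moves $M_2$ with $j=1$, we can make $x'$ unimodular.
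\end{proof}

\begin{proof}[Proof of Proposition \ref{transitive}]
Since $T_{u,w}^{-1}=T_{u,-w}$, it suffices to move $v$ to $e_1$. By
Lemma \ref{unimodular} we may assume that $x'$ is unimodular, and then
the moves $M_1$ with $l=1$ allow us to make $x_1=1$. Write
$v=e_1+y_1f_1+w$, with $w$ orthogonal to $e_1$ and $f_1$. Then
$T_{f_1,-w}(v)$ has the form $e_1+cf_1$. As it is isotropic, $c=0$.
\end{proof}

\end{document}
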